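\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\proj}{proj}

\title{Intrinsic volume approximation of arbitrary convex bodies\\ by polytopes in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By theorems of Macbeath and Schneider, no convex body is harder to approximate by inscribed polytopes than the Euclidean ball if the error is measured by volume or by mean width. We prove that in high dimensions this remains true, on the exponential scale, for every intrinsic volume, and for circumscribed polytopes as well. For fixed $\alpha\in(0,1)$, each convex body $K\subset\R^n$ lies between polytopes $P$ and $Q$, with $(1-\alpha^2)^{-n/2+o(n)}$ vertices and facets respectively, such that $V_j(P)\ge\alpha^jV_j(K)$ and $V_j(Q)\le\alpha^{-j}V_j(K)$ for all $j$ at once. The ball shows that the exponent is optimal for each $j$.

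We also determine how many oracle calls a deterministic algorithm needs to estimate $V_j$ within a factor $(1+\eps)^j$. The answer is $(1+1/\eps)^{n/2+o(n)}$ for every $j$. For the volume, this gives the exact constant in the lower bound of B\'ar\'any and F\"uredi and shows that it is attained.
\end{abstract}

\section{Introduction}

How many vertices or facets a polytope needs in order to resemble a given convex body is an old question of convex geometry. Accounts of the subject can be found in the surveys \cite{Bronshtein,HoehnerSurvey,PSW} and in the book \cite{Gruber}.

This article is about the worst case: which convex body is the hardest to approximate? We measure the error by the intrinsic volumes $V_0,\dots,V_n$, which are the coefficients in Steiner's formula
\[
|K+rB_n|=\sum_{j=0}^n r^{n-j}|B_{n-j}|\,V_j(K),\qquad r\ge0 .
\]
Here $B_n$ is the Euclidean unit ball and $|\cdot|$ is the volume. Up to normalization, $V_n$, $V_{n-1}$ and $V_1$ are the volume, the surface area and the mean width. For a convex body $K\subset\R^n$, an index $j\in\{1,\dots,n\}$ and $\alpha\in(0,1)$, put
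\begin{align*}
N_j^i(K,\alpha)&:=\text{least number of vertices of a polytope $P\subset K$ with }V_j(P)\ge\alpha^{j}V_j(K),\\
N_j^o(K,\alpha)&:=\text{least number of facets of a polytope $Q\supset K$ with }V_j(Q)\le\alpha^{-j}V_j(K).
\end{align*}
Extending a planar result of Sas \cite{Sas}, Macbeath \cite{Macbeath} proved in 1951 that
\begin{equation}\label{eq:macbeath}
N_n^i(K,\alpha)\le N_n^i(B_n,\alpha)
\end{equation}
for every $K$. At the other end of the scale one has
\begin{equation}\label{eq:schneider}
N_1^i(K,\alpha)\le N_1^i(B_n,\alpha),\qquad N_1^o(K,\alpha)\le N_1^o(B_n,\alpha),
\end{equation}
which goes back to Schneider \cite{Schneider67}; see also \cite[Sec.~5]{HoehnerSym}.

These inequalities can be proved with Steiner symmetrization, which preserves $V_n$, and Minkowski symmetrization, which preserves $V_1$. Neither symmetrization preserves $V_j$ for $1<j<n$, and we know of no counterpart of \eqref{eq:macbeath} and \eqref{eq:schneider} for these indices, not even for the surface area. For circumscribed polytopes the exact inequality already fails for the volume: a triangle containing a parallelogram has at least twice its area, while for the disc the ratio $3\sqrt3/\pi<2$ suffices. See \cite[Sec.~7.2]{GHK} for a recent discussion of such extremal problems.

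We show that the ball is nevertheless the worst case for all of these problems as $n\to\infty$, in the sense that it has the largest exponential rate.

\medskip
The same question lies behind the hardness of computing volumes. Elekes \cite{Elekes} and B\'ar\'any and F\"uredi \cite{BF87,BF88} proved that a deterministic algorithm with oracle access to a convex body needs many calls to estimate its volume, because it cannot distinguish the ball from two polytopes determined by its queries. Whether this is the only obstruction amounts to asking whether every body can be enclosed between two polytopes as efficiently as the ball, and whether these can be found without knowing the body. We prove that this is so, again for all intrinsic volumes.

In place of symmetrization we use a transport map. We send the Gaussian measure to the log-concave density whose total mass is the Wills functional $W(K)=\sum_jV_j(K)$, and then smooth the map with the Ornstein--Uhlenbeck semigroup. Smoothing with parameter $\alpha$ shrinks volumes by at most $\alpha^n$, and it shrinks distances to $K$ by at least $\alpha$ in the mean square. The two effects balance exactly in the Wills functional.

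\subsection*{Organization of the paper}
The results are stated in Section~\ref{sec:results}, and Section~\ref{sec:prelim} contains the background we rely on. Section~\ref{sec:wills} treats the Wills functional and deduces the bounds for large $j$. Bounded $j$ requires a different argument, which is given in Section~\ref{sec:small}. In Section~\ref{sec:final} we prove the lower bounds and complete the proofs of the main theorems. Three auxiliary estimates are proved in the Appendix.

\section{Statement of the principal results}\label{sec:results}

We write $[n]:=\{1,\dots,n\}$. Suprema and infima over $K$ range over all convex bodies in $\R^n$; no symmetry, smoothness or special position is assumed.

\subsection{Inscribed and circumscribed polytopes}

\begin{theorem}\label{thm:main}
Fix $\alpha\in(0,1)$ and let $n\to\infty$.
\begin{enumerate}
\item[i)] For every convex body $K\subset\R^n$ there are polytopes $P\subset K\subset Q$, with at most $(1-\alpha^2)^{-n/2+o(n)}$ vertices and facets respectively, such that
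\[
V_j(P)\ge\alpha^jV_j(K)\quad\text{and}\quad V_j(Q)\le\alpha^{-j}V_j(K)\qquad\text{for all }j\in[n].
\]
The term $o(n)$ does not depend on $K$.
\item[ii)] Uniformly in $j\in[n]$, each of the four numbers
\[
\sup_KN_j^i(K,\alpha),\qquad N_j^i(B_n,\alpha),\qquad \sup_KN_j^o(K,\alpha),\qquad N_j^o(B_n,\alpha)
\]
equals $(1-\alpha^2)^{-n/2+o(n)}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} is an asymptotic statement. We do not know whether the exact inequality $N_j^i(K,\alpha)\le N_j^i(B_n,\alpha)$ holds for $1<j<n$.
\end{remark}

\subsection{Deterministic estimation of intrinsic volumes}\label{sec:model}

We use the following oracle model. The algorithm is given an origin-symmetric ellipsoid $\cE_0$ with $\cE_0\subset K\subset n^2\cE_0$. In one \emph{call} it does one of two things:
\begin{itemize}
\item it submits a point $x$, and either learns that $x\in K$ or receives a vector $\theta$ with $\ip{y}{\theta}<\ip{x}{\theta}$ for all $y\in K$;
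\item it submits a vector $\theta\neq o$ and receives a point of $K$ that maximizes $\ip{\cdot}{\theta}$.
\end{itemize}
It \emph{estimates $V_j$ within a factor $\lambda$} if, for every such $K$ and all valid answers, it returns a number $v$ with $v\le V_j(K)\le\lambda v$.

\begin{theorem}\label{thm:oracle}
Fix $\eps>0$. Uniformly in $j\in[n]$, the least number of calls with which a deterministic algorithm can estimate $V_j$ within a factor $(1+\eps)^j$ is
\[
\left(1+\frac1\eps\right)^{n/2+o(n)}.
\]
A single algorithm attains this bound for all $j\in[n]$ simultaneously.
\end{theorem}

\begin{remark}
As in the lower bounds of \cite{BF87,BF88,Elekes}, only the calls are counted. We make no claim about running time. The model is the exact-arithmetic version of the one in \cite{GLS}, where an ellipsoid such as $\cE_0$ is found, after a translation, with polynomially many calls, and where the usual oracles are polynomially equivalent.
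\end{remark}

\subsection{Nonasymptotic bounds and the Wills functional}

The next two theorems allow $\alpha$ to depend on $n$. Set
\begin{equation}\label{eq:M}
M=M(n,\alpha):=(1-\alpha^2)^{-n/2}\exp\big(12\alpha\sqrt{n\ln n}\,\big).
\end{equation}

\begin{theorem}\label{thm:finite}
There is an absolute constant $C$ with the following property. Let $n\ge C$, $\alpha\in[n^{-1/2},1)$ and $N=n^CM$, and let $K\subset\R^n$ be a convex body.
\begin{enumerate}
\item[i)] Some polytope $P\subset K$ with at most $N$ vertices satisfies $V_j(K)\le C\sqrt j\,\alpha^{-j}V_j(P)$ for all $j\in[n]$.
\item[ii)] Some polytope $Q\supset K$ with at most $N$ facets satisfies $V_j(Q)\le C\sqrt j\,\alpha^{-j}V_j(K)$ for all $j\in[n]$.
\item[iii)] A deterministic algorithm with at most $N$ calls finds polytopes $P\subset K\subset Q$, with at most $N$ vertices and facets respectively, such that $V_j(Q)\le C\sqrt j\,\alpha^{-2j}V_j(P)$ for all $j\in[n]$.
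\end{enumerate}
\end{theorem}

The factor $\sqrt j$ is the cost of extracting one coefficient from the Wills functional, for which we prove the following.

\begin{theorem}\label{thm:wills}
Parts i), ii) and iii) of Theorem~\ref{thm:finite} hold with the inequalities replaced by
\[
\text{i) }\ W(K)\le C\,W(P/\alpha),\qquad \text{ii) }\ W(Q)\le C\,W(K/\alpha),\qquad \text{iii) }\ W(Q)\le C\,W(P/\alpha^2).
\]
\end{theorem}

If $j$ grows with $n$, then Theorem~\ref{thm:finite} is sharp for all superpolynomial $N$.

\begin{corollary}\label{cor:moderate}
Let $N=N(n)$ and $j=j(n)\in[n]$ satisfy $\ln N/\ln n\to\infty$ and $j\to\infty$, and put $\rho:=\sqrt{1-N^{-2/n}}$. Then
\[
\inf_K\sup_{P}\left(\frac{V_j(P)}{V_j(K)}\right)^{1/j}=(1+o(1))\rho,\qquad
\sup_K\inf_{Q}\left(\frac{V_j(Q)}{V_j(K)}\right)^{1/j}=\frac{1+o(1)}{\rho},
\]
where $P\subset K$ has at most $N$ vertices and $Q\supset K$ has at most $N$ facets. Both formulas also hold for the single body $K=B_n$. The best factor within which $V_j$ can be estimated deterministically with $N$ calls is $\big((1+o(1))\rho^{-2}\big)^j$.
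\end{corollary}

\subsection{Comparison with earlier results}

\begin{enumerate}
\item For inscribed polytopes with $j\in\{1,n\}$, and for circumscribed polytopes with $j=1$, the comparison with the ball is known exactly by \eqref{eq:macbeath} and \eqref{eq:schneider}. These inequalities are the usual means of passing from the ball to all bodies; see for instance \cite[Sec.~5.1]{HSW}. Gorodzha, Hoehner and Kur \cite{GHK} showed that Macbeath's principle fails if the polytope may have arbitrary position.

\item For the ball itself, with $n$ fixed and $N\to\infty$, Besau, Hoehner and Kur \cite{BHK} estimated the best approximation in each intrinsic volume and found polytopes that are nearly optimal for all of them at once. Our lower bounds pass from $V_1$ and $V_n$ to the other indices by the extended isoperimetric inequality, as theirs do.

\item An inclusion $P\subset K\subset\lambda P$ controls all intrinsic volumes. Nasz\'odi, Nazarov and Ryabogin \cite{NNR} obtain $\lambda=1+\eps$ with $e^{O(n)}\eps^{-(n-1)/2}$ vertices for small $\eps$, and Barvinok \cite{Barvinok} treats large $\lambda$ for symmetric bodies. These bounds do not give the exponent in Theorem~\ref{thm:main}. Inclusions can also be much more expensive: Huang and Rudelson \cite{HR} construct centered bodies for which $N$ vertices force $\lambda\ge cn/\ln N$, whereas the ratio in Corollary~\ref{cor:moderate} is of order $\sqrt{n/\ln N}$ for subexponential $N$.

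\item For the volume, B\'ar\'any and F\"uredi \cite{BF87,BF88} showed that polynomially many calls cannot give a factor below $(cn/\ln n)^n$, and that the factor $(1+\eps)^n$ needs a number of calls of the form $(1+c/\eps)^{n/2}$. Betke and Henk \cite{BH} reach essentially the factor $n!$ in polynomial time. Improving on Dadush and Vempala \cite{DV}, Dadush \cite{Dadush} reaches $(1+\eps)^n$ in time $2^{O(n)}(1+1/\eps)^n$, and he points out the remaining factor $2$ in the exponent. Theorem~\ref{thm:oracle} closes this gap for the number of calls and removes the factor $2^{O(n)}$.
\end{enumerate}

Several of our tools have well-known precedents. Lemma~\ref{lem:smooth} combines a transport map, a Gaussian rotation and the concavity of $\ln\det$, as does Rioul's proof \cite{Rioul} of the entropy power inequality. Lemma~\ref{lem:regular} is the standard information density estimate of Gaussian rate--distortion theory, and Lemma~\ref{lem:W}~iii) is a one-variable form of Gurvits's capacity bound \cite{Gurvits}. Greedy constructions of approximating polytopes were used by Sch\"utt \cite{Schutt}.

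\section{Preliminaries}\label{sec:prelim}

Our general references are \cite{SchneiderBook} for convex bodies and \cite{AGM} for John's theorem, nets and Gaussian inequalities.

\paragraph{Notation and conventions.}
A convex body is a compact convex set with nonempty interior. We write $o$ for the origin, $\|\cdot\|$ for the Euclidean norm, $h_L$ for the support function of $L$, and $\proj_L$ for the nearest point map onto $L$. The letter $\sigma$ denotes the uniform probability measure on a Euclidean unit sphere. The unit sphere of a $k$-dimensional normed space has an $\eps$-net with at most $(3/\eps)^k$ points for $\eps\le1$. Throughout, $n$ exceeds a suitable absolute constant.

\subsection{Background on intrinsic volumes}

The functional $V_j$ is monotone, translation invariant and homogeneous of degree $j$. We use four further facts.

The Alexandrov--Fenchel inequality implies that the sequence $k!\,V_k(L)$ is log-concave \cite{McMullen}, and it gives the extended isoperimetric inequality
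\begin{equation}\label{eq:iso}
\left(\frac{|L|}{|B_n|}\right)^{1/n}\le\left(\frac{V_j(L)}{V_j(B_n)}\right)^{1/j}\le\int h_L\,d\sigma .
\end{equation}
If $J$ is a linear map of operator norm at most $1$, then \cite{PP}
\begin{equation}\label{eq:contr}
V_j(JL)\le V_j(L).
\end{equation}
If $G$ is a $j\times n$ matrix with independent standard Gaussian entries, then Tsirelson's formula \cite{Tsirelson} and Kubota's formula give
\begin{equation}\label{eq:tsirelson}
\E\,V_k(GL)=c_{j,k}V_k(L),\qquad 0\le k\le j,
\end{equation}
with positive constants $c_{j,k}$ that depend neither on $n$ nor on $L$. Finally, integrating Steiner's formula yields Hadwiger's identity \cite{Hadwiger}
\begin{equation}\label{eq:hadwiger}
\int_{\R^n}e^{-\lambda\pi\dist(z,L)^2}dz=\sum_{k=0}^n\lambda^{-(n-k)/2}V_k(L),\qquad\lambda>0 .
\end{equation}
For $\lambda=1$ the right-hand side is $W(L)$. We put $\tau_j(L):=V_j(L)/V_{j-1}(L)$.

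\begin{lemma}\label{lem:W}
Let $L\subset\R^n$ be a convex body.
\begin{enumerate}
\item[i)] $W(L)\le W(\lambda L)\le\lambda^nW(L)$ for $\lambda\ge1$.
\item[ii)] $W(L+\frac1nB_n)\le2W(L)$.
\item[iii)] If $j\in[n]$ and $\tau=\tau_j(L)$, then $\tau^jW(L/\tau)=\sum_{k=0}^n\tau^{j-k}V_k(L)\le e\sqrt j\,V_j(L)$.
\end{enumerate}
\end{lemma}
The proof is in the Appendix.

\subsection{Gaussian measure and optimal transport}

Let $\gamma$ be the standard Gaussian measure on $\R^n$. For $s\in(0,1)$ the Ornstein--Uhlenbeck operator is
\[
U_sf(g):=\int f\big(sg+\sqrt{1-s^2}\,\xi\big)\,d\gamma(\xi).
\]
It preserves integrals against $\gamma$, it is a contraction of $L^2(\gamma)$, and $U_sU_t=U_{st}$. By the Hermite expansion, a vector-valued $f\in L^2(\gamma)$ with mean zero satisfies
\begin{equation}\label{eq:gap}
\int\|U_sf\|^2d\gamma\le s^2\int\|f\|^2d\gamma .
\end{equation}

Given $\alpha\in(0,1)$, let $\nu_g$ be the Gaussian measure with mean $\alpha g$ and covariance $(1-\alpha^2)I$, so that $U_\alpha f(g)=\int f\,d\nu_g$. Call $g$ \emph{regular} if $\nu_g(\{d\nu_g/d\gamma>M\})\le n^{-18}$, with $M$ as in \eqref{eq:M}. For regular $g$ and every Borel set $A$ we then have
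\begin{equation}\label{eq:regular}
\nu_g(A)\le M\gamma(A)+n^{-18}.
\end{equation}

\begin{lemma}\label{lem:regular}
The points that are not regular form a set of Gaussian measure at most $n^{-18}$.
\end{lemma}
This is also proved in the Appendix. We need the following theorem of Brenier and McCann.

\begin{theorem}[{see \cite[Thms.~2.12 and 4.8]{Villani}}]\label{thm:brenier}
Let $p$ be a positive probability density on $\R^n$ with finite second moment. There is a convex function $\varphi$ on $\R^n$ whose gradient $T$ pushes $\gamma$ forward to $p$. The distributional Hessian of $\varphi$ is a positive semidefinite matrix-valued measure, and the density $H$ of its absolutely continuous part satisfies
\[
(2\pi)^{-n/2}e^{-\|g\|^2/2}=p(T(g))\det H(g)\qquad\text{for almost every }g.
\]
\end{theorem}

\subsection{A preliminary position}\label{sec:position}

By John's theorem, every convex body has a translate $K$ with $\cE_0\subset K\subset n^2\cE_0$ for some origin-symmetric ellipsoid $\cE_0$. In the oracle model this ellipsoid is given. Put $\cE:=\cE_0/\sqrt n$. Using the principal axes, inscribe a cross-polytope $P_0$ in $\cE_0$ and circumscribe a box $Q_0$ about $n^2\cE_0$. Then $P_0$ has $2n$ vertices, $Q_0$ has $2n$ facets, and
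\begin{equation}\label{eq:position}
\cE\subset P_0\subset K\subset Q_0\subset n^3\cE .
\end{equation}
We assume \eqref{eq:position} in Sections~\ref{sec:wills} and~\ref{sec:small}. A convex body $L$ is \emph{admissible} if $\cE\subset L\subset n^3\cE$. The polytopes $P$ and $Q$ constructed there satisfy $P_0\subset P\subset K\subset Q\subset Q_0$, so they are admissible.

\section{Approximation of the Wills functional}\label{sec:wills}

Here we prove Theorems~\ref{thm:wills} and~\ref{thm:finite}. Fix $\alpha\in[n^{-1/2},1)$ and set $\delta:=n^{-5}/M$.

In the proof of Theorem~\ref{thm:wills} we may assume that
\begin{equation}\label{eq:thick}
n^{-5}B_n\subset\cE .
\end{equation}
To see this, let $S$ be the linear map that stretches each semiaxis of $\cE$ shorter than $n^{-5}$ to that length and fixes the other semiaxes. Then $\|Sx-x\|\le1/n$ on $n^4\cE$. By Lemma~\ref{lem:W}~ii), the numbers $W(SL)$ and $W(L)$ differ by a factor of at most $2$ whenever $L\subset n^4\cE$. Since $\alpha^{-2}\le n$, this applies to all the bodies in the theorem. So it suffices to treat $SK$ and to map the resulting polytopes back.

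\subsection{The smoothed transport map}

For a convex body $L$, let $T_L$ be the map of Theorem~\ref{thm:brenier} for the density
\[
p(z)=e^{-\pi\dist(z,L)^2}/W(L),
\]
and let $X_L:=\proj_L\circ\,T_L$. We fix a Borel version of $X_L$ that is defined everywhere and takes values in $L$. The following lemma is the main step.

\begin{lemma}\label{lem:smooth}
Let $L$ and $D$ be convex bodies and let $s\in[1/n,1)$. If $\gamma(\{U_sX_L\notin D\})\le n^{-7}$, then $W(L)\le2W(D/s)$.
\end{lemma}

\begin{proof}
Write $T=T_L$, $X=X_L$ and $Y=T-X$, so that $\|Y\|=\dist(T,L)$. The gradient of $p$ is $-2\pi(z-\proj_Lz)p(z)$ and has integral zero. Hence $\int Y\,d\gamma=0$. By \eqref{eq:hadwiger},
\[
\int e^{-\lambda\pi\|Y\|^2}d\gamma=\sum_{k=0}^n\frac{V_k(L)}{W(L)}(1+\lambda)^{-(n-k)/2}\qquad(\lambda\ge0).
\]
So the law of $\pi\|Y\|^2$ is a mixture of gamma distributions with shape parameters at most $n/2$, and its $L^2(\gamma)$-norm is at most $n$. The same bound holds for $\|g\|^2/2$. Theorem~\ref{thm:brenier} gives
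\begin{equation}\label{eq:MA}
\ln\det H=\ln W(L)+\pi\|Y\|^2-\tfrac12\|g\|^2-\tfrac n2\ln(2\pi)
\end{equation}
almost everywhere. In particular $\ln\det H\in L^2(\gamma)$.

Consider $F:=s^{-1}U_sT$. As $T\in L^2(\gamma)$, this map is smooth. Its Jacobian matrix $F'(g)$ is the integral of the Gaussian kernel of $U_s$ against the distributional Hessian of $\varphi$; the factor $s$ from the chain rule cancels $s^{-1}$. Thus $F'$ is symmetric and $F'-U_sH$ is positive semidefinite. By the concavity of $\ln\det$,
\begin{equation}\label{eq:jac}
\ln\det F'\ge\ln\det U_sH\ge U_s(\ln\det H)>-\infty .
\end{equation}
Hence $F'$ is positive definite everywhere, and $F$ is injective.

Let $\cG:=\{U_sX\in D\}$. On $\cG$ we have $\dist(F,D/s)\le\|U_sY\|/s$. We substitute $z=F(g)$ in the integral for $W(D/s)$ and use \eqref{eq:MA} and \eqref{eq:jac}. This gives
\[
W(D/s)\ge\int_{\cG}e^{-\pi\|U_sY\|^2/s^2}\det F'\,dg\ge W(L)\int_{\cG}e^{\psi}\,d\gamma,
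\]
where
\[
\psi:=\pi U_s\big(\|Y\|^2\big)-\frac{\pi}{s^2}\|U_sY\|^2+\frac12\|g\|^2-\frac12U_s\big(\|g\|^2\big).
\]
By \eqref{eq:gap} we have $\int\psi\,d\gamma\ge0$. Since $\|U_sY\|^2\le U_s(\|Y\|^2)$ and $s\ge1/n$, the $L^2(\gamma)$-norm of $\psi$ is at most $4n^3$. The Cauchy--Schwarz inequality now gives $\int_{\cG}\psi\,d\gamma\ge-4n^3\cdot n^{-7/2}$. By Jensen's inequality,
\[
\int_{\cG}e^\psi d\gamma\ge\gamma(\cG)\exp\left(-\frac{4}{\sqrt n\,\gamma(\cG)}\right)\ge\frac12 .\qedhere
\]
\end{proof}

The next lemma measures the effect of cutting off part of a body.

\begin{lemma}\label{lem:cut}
Let $L'\subset L$ be admissible and let $\kappa>0$. If $\gamma(\{X_L\notin L'+\frac1n\cE\})\ge\kappa$, then $W(L')\le(1-\kappa n^{-12})W(L)$. Consequently, a decreasing chain of admissible bodies contains at most $3n^{13}(\ln n)/\kappa$ such steps.
\end{lemma}

\begin{proof}
For $z\in\R^n$ and $x\in L$ we have $\|z-x\|^2\ge\|z-\proj_Lz\|^2+\|\proj_Lz-x\|^2$. Minimizing over $x\in L'$ and integrating, we obtain
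\[
W(L')\le W(L)\int e^{-\pi\dist(X_L,L')^2}d\gamma .
\]
By \eqref{eq:thick}, $\dist(X_L,L')\ge n^{-6}$ on a set of measure at least $\kappa$. This proves the first claim. The second follows because $W(\cE)\le W(L)\le n^{3n}W(\cE)$ for admissible $L$.
\end{proof}

\subsection{Quantiles}

Let $\Theta$ be an $n^{-5}$-net of the unit sphere of the norm $h_\cE$, with $\ln\#\Theta\le n^2$. Let $f:\R^n\to n^3\cE$ be a Borel map, and let $\cB$ be a Borel set with $\gamma(\cB)\le n^{-13}$. For $\theta\in\Theta$ define
\[
q_\theta(f,\cB):=\min\big\{q\in\R:\ \gamma(\{g\notin\cB:\ip{f(g)}{\theta}>q\})\le\delta\big\}.
\]
This number does not increase when $\cB$ grows. The set of $g\notin\cB$ with $\ip{f(g)}{\theta}\ge q_\theta(f,\cB)$ has measure at least $\delta$. Averaging over $\theta$ gives the following property.

\begin{itemize}
\item[$(*)$] For each nonempty $\Theta'\subset\Theta$ there is $g\notin\cB$ such that $\ip{f(g)}{\theta}\ge q_\theta(f,\cB)$ for at least $\delta\cdot\#\Theta'$ of the vectors $\theta\in\Theta'$.
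\end{itemize}

\begin{lemma}\label{lem:quantile}
Let $D$ be a convex body with $\cE\subset D\subset2n^3\cE$. If $q_\theta(f,\cB)\le h_D(\theta)$ for all $\theta\in\Theta$, then
\[
\gamma\big(\{U_\alpha f\notin(1+\tfrac1n)D\}\big)\le n^{-7}.
\]
\end{lemma}

\begin{proof}
We have $\int\nu_g(\cB)\,d\gamma(g)=\gamma(\cB)$. By Markov's inequality and Lemma~\ref{lem:regular}, every $g$ outside a set of measure $n^{-8}+n^{-18}\le n^{-7}$ is regular and satisfies $\nu_g(\cB)\le n^{-5}$. Fix such a $g$. For $\theta\in\Theta$, inequality \eqref{eq:regular} gives
\[
\nu_g(\{\ip{f}{\theta}>h_D(\theta)\})\le n^{-5}+M\delta+n^{-18}\le3n^{-5}.
\]
Since $\ip{f}{\theta}\le n^3$ and $h_D(\theta)\ge1$, it follows that $\ip{U_\alpha f(g)}{\theta}\le h_D(\theta)+3n^{-2}$. Passing from $\Theta$ to an arbitrary $\theta$ with $h_\cE(\theta)=1$ adds at most $3n^3\cdot n^{-5}$. Finally, $h_D(\theta)+6n^{-2}\le(1+\frac1n)h_D(\theta)$.
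\end{proof}

\subsection{Proof of Theorem~\ref{thm:wills}~i): Inscribed polytopes}

Start with $P=P_0$. As long as the set $\Theta':=\{\theta\in\Theta:q_\theta(X_K,\emptyset)>h_P(\theta)\}$ is nonempty, choose $g$ by $(*)$ and replace $P$ by $\conv(P\cup\{X_K(g)\})$. Each step multiplies $\#\Theta'$ by at most $1-\delta$, so there are at most $n^2/\delta+1$ steps. For the final polytope, Lemmas~\ref{lem:quantile}, \ref{lem:smooth} and~\ref{lem:W}~i) give
\[
W(K)\le2W\big((1+\tfrac1n)P/\alpha\big)\le2e\,W(P/\alpha).
\]
This proves part i).\qed

\subsection{Proof of Theorem~\ref{thm:wills}~ii): Circumscribed polytopes}

Start with $Q=Q_0$. Suppose that $q_\theta(X_Q,\emptyset)>(1+\frac1n)h_K(\theta)$ for some $\theta\in\Theta$, and put
\[
Q':=\{x\in Q:\ip{x}{\theta}\le h_K(\theta)\}.
\]
As $h_K(\theta)\ge1=h_\cE(\theta)$, we have $X_Q\notin Q'+\frac1n\cE$ on a set of measure at least $\delta$. Replace $Q$ by $Q'$ and repeat. By Lemma~\ref{lem:cut}, the process stops after at most $3n^{13}(\ln n)/\delta$ steps. At that point Lemma~\ref{lem:quantile} applies with $f=X_Q$ and $D=(1+\frac1n)K$. Lemma~\ref{lem:smooth} then gives $W(Q)\le2e^2\,W(K/\alpha)$.\qed

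\subsection{Proof of Theorem~\ref{thm:wills}~iii): The algorithm}

The algorithm maintains polytopes $P\subset K\subset Q$, starting from $P_0$ and $Q_0$, and it works in rounds. At the beginning of a round it sets $L:=Q$, $X:=X_L$ and $f:=U_\alpha X$. These stay fixed during the round. From the current $P$ and $Q$ it forms the sets
\begin{align*}
\cR&:=\{g:X(g)\notin(1+\tfrac1n)Q\},\\
\cB&:=\{g:\text{$g$ is not regular, or }\nu_g(\cR)>n^{-5}\},\\
\Theta'&:=\{\theta\in\Theta:q_\theta(f,\cB)>(1+\tfrac2n)h_P(\theta)\}.
\end{align*}
If $\gamma(\cR)<n^{-19}$, then $\gamma(\cB)\le n^{-18}+n^{-14}\le n^{-13}$, so that $\Theta'$ is defined. The algorithm repeats the first of the following rules that applies.
\begin{enumerate}
\item[(a)] If $\gamma(\cR)\ge n^{-19}$, begin a new round.
\item[(b)] If $\Theta'$ is empty, stop and return $P$ and $Q$.
\item[(c)] Choose $g\notin\cB$ by $(*)$ and submit the point $x:=f(g)/(1+\frac2n)$. If $x\in K$, replace $P$ by $\conv(P\cup\{x\})$. If the answer is a separating vector $\theta$, replace $Q$ by $\{y\in Q:\ip{y}{\theta}\le\ip{x}{\theta}\}$.
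\end{enumerate}
All choices depend only on $\cE_0$ and on earlier answers, so they can be fixed in advance by a deterministic rule.

\paragraph{Calls within a round.}
During a round $P$ grows and $Q$ shrinks. Hence $\cR$ and $\cB$ grow, and $\Theta'$ shrinks. A positive answer multiplies $\#\Theta'$ by at most $1-\delta$, so there are at most $n^2/\delta+1$ positive answers.

Now consider a negative answer. Normalize $\theta$ by $h_\cE(\theta)=1$, and put $b:=\ip{x}{\theta}\ge h_K(\theta)\ge1$. The function $\ip{X}{\theta}$ is at most $n^3$, and its mean under $\nu_g$ is $(1+\frac2n)b$. Therefore
\[
\nu_g\big(\{\ip{X}{\theta}>(1+\tfrac1n)b\}\big)\ge n^{-4}.
\]
This event is contained in the updated set $\cR$. The previous set $\cR$ had $\nu_g$-measure at most $n^{-5}$, because $g\notin\cB$. As $g$ is regular, \eqref{eq:regular} shows that $\gamma(\cR)$ increases by at least $(n^{-4}-n^{-5}-n^{-18})/M\ge\delta$. So there are at most $1/\delta$ negative answers.

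\paragraph{The number of rounds.}
We have $Q+\frac1n\cE\subset(1+\frac1n)Q$. When rule (a) applies, Lemma~\ref{lem:cut} therefore applies to $Q\subset L$ with $\kappa=n^{-19}$. Hence there are at most $3n^{32}\ln n+1$ rounds, and at most $n^{35}/\delta=n^{40}M$ calls in total. Each call adds at most one vertex to $P$ or one facet to $Q$.

\paragraph{The output.}
When rule (b) applies, we use Lemma~\ref{lem:quantile} with $D=(1+\frac2n)P$. Since $U_\alpha f=U_{\alpha^2}X_L$ and $\alpha^2\ge1/n$, Lemma~\ref{lem:smooth} gives
\[
W(Q)\le W(L)\le2W\big((1+\tfrac1n)(1+\tfrac2n)P/\alpha^2\big)\le2e^3\,W(P/\alpha^2).
\]
This completes the proof of Theorem~\ref{thm:wills}.\qed

\subsection{Proof of Theorem~\ref{thm:finite}: From the Wills functional to intrinsic volumes}

Let $\mathcal T$ be the set of the numbers $e^{k/n}/\tau_j(\cE)$, where $j\in[n]$ and $k$ is an integer with $|k|\le4n^2\ln n+1$. It has at most $n^4$ elements. For each $t\in\mathcal T$, apply the relevant part of Theorem~\ref{thm:wills} to $tK$ and scale the polytopes back. Let $P$ be the convex hull of all the inner polytopes, and let $Q$ be the intersection of all the outer ones.

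In parts i), ii) and iii), let $(L',L)$ be the pair $(K,P/\alpha)$, $(Q,K/\alpha)$ and $(Q,P/\alpha^2)$, respectively. By monotonicity,
\[
W(tL')\le C\,W(tL)\qquad\text{for all }t\in\mathcal T .
\]
Fix $j$ and put $\tau=\tau_j(L)$. Since $\cE\subset L\subset n^4\cE$, we have $n^{-4n}\le\tau/\tau_j(\cE)\le n^{4n}$. So some $t\in\mathcal T$ satisfies $1/\tau\le t\le e^{1/n}/\tau$. By Lemma~\ref{lem:W}~i) and iii),
\[
V_j(L')\le\tau^jW(L'/\tau)\le\tau^jW(tL')\le C\tau^jW(tL)\le eC\tau^jW(L/\tau)\le e^2C\sqrt j\,V_j(L).
\]
This is the claim, after enlarging $C$.\qed

\section{Intrinsic volumes of bounded degree}\label{sec:small}

For bounded $j$ the factor $C\sqrt j$ in Theorem~\ref{thm:finite} is not negligible. In this section we remove it.

\begin{proposition}\label{prop:small}
Fix $\alpha\in(0,1)$, $j\ge1$ and $\eta>0$. For all sufficiently large $n$, parts i), ii) and iii) of Theorem~\ref{thm:finite} hold for this single index $j$, with $1+\eta$ in place of $C\sqrt j$ and with $N=(1-\alpha^2)^{-n/2+o(n)}$, uniformly in $K$.
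\end{proposition}

The idea is that, as far as $V_j$ is concerned, a convex body may be averaged over all rotations that fix a suitable subspace of bounded dimension. After this averaging the problem is linear in the support function.

For a proper subspace $E\subset\R^n$ and a convex body $L$, define
\[
\bar h_L(u,s):=\int h_L(u+sv)\,d\sigma(v),\qquad u\in E,\ s\in\R,
\]
where the integral is over the unit sphere of $E^\perp$. This function is sublinear on $E\times\R$.

\subsection{Reduction to a subspace of bounded dimension}

\begin{lemma}\label{lem:tube}
For $j\ge1$ and $\beta>0$ there is $m=m(j,\beta)$ with the following property. If $n\ge m$ and $Q\subset\R^n$ is a convex body containing $o$, then $Q\subset E+\beta\tau_j(Q)B_n$ for some subspace $E$ of dimension $m-1$.
\end{lemma}

\begin{proof}
Let $m$ be a multiple of $j$. Choose $x_1,\dots,x_m\in Q-Q$ that span a parallelotope of maximal $m$-dimensional volume. Let $r$ be the least distance from one of the $x_i$ to the linear span of the others. We may assume that it is attained by $x_m$. Let $E$ be the span of $x_1,\dots,x_{m-1}$. By maximality, $Q\subset Q-Q\subset E+rB_n$. Moreover, $\|\sum_ic_ix_i\|\ge r\max_i|c_i|$ for all real $c_i$.

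Let $G$ be a $j\times n$ Gaussian matrix, let $G'$ consist of its first $j-1$ rows, and let $\xi$ be its last row. Condition on $G'$, and split $x_1,\dots,x_m$ into $m/j$ blocks of $j$ vectors. The vectors of the $b$th block have a linear combination $y_b\in\ker G'$ whose coefficients have absolute values summing to $1$. The points $y_b$ lie in $Q-Q$, and their mutual distances are at least $r/j$. By Sudakov's inequality,
\[
\E_\xi\max_b\ip{\xi}{y_b}\ge\frac{cr}{j}\sqrt{\ln(m/j)}
\]
with an absolute constant $c>0$.

The set $GQ\subset\R^j$ has a chord of length at least $\max_b\ip{\xi}{y_b}$ parallel to the last coordinate axis, and its projection along this axis is $G'Q$. The Steiner symmetral of $GQ$ in this direction contains a double cone over $G'Q$ whose apices are that far apart. Hence
\[
|GQ|\ge\frac1j\,|G'Q|\,\max_b\ip{\xi}{y_b},
\]
where $|G'Q|$ is a $(j-1)$-dimensional volume, equal to $1$ if $j=1$. Taking expectations and using \eqref{eq:tsirelson}, we get $V_j(Q)\ge c_jr\sqrt{\ln(m/j)}\,V_{j-1}(Q)$, with $c_j>0$ depending only on $j$. So $r\le\beta\tau_j(Q)$ if $m$ is large enough.
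\end{proof}

The next fact is proved in the Appendix.

\begin{lemma}\label{lem:random}
For $j\ge1$ and $\eta_1>0$ there is $\beta_1>0$ with the following property. Let $A$ be a random compact convex subset of $\R^j$, and let $Z\subset\R^j$ be a fixed compact convex set containing $o$. If $\E|h_A(\theta)-h_Z(\theta)|^j\le(\beta_1\|\theta\|)^j$ for all $\theta$, then
\[
\big|\,\E|A|-|Z|\,\big|\le\eta_1|Z+B_j| .
\]
\end{lemma}

\begin{lemma}\label{lem:compare}
For $j\ge1$ and $\eta_2>0$ there is $\beta>0$ with the following property. Let $n\ge j$, let $E\subset\R^n$ be a proper subspace, and let $\tau>0$. If $L,L'\subset E+\beta\tau B_n$ are convex bodies containing $o$ and $\bar h_L\le\bar h_{L'}$, then
\[
V_j(L)\le V_j(L')+\eta_2\sum_{k=0}^j\tau^{j-k}V_k(L').
\]
\end{lemma}

\begin{proof}
By homogeneity we may take $\tau=1$. Let $G$ be a $j\times n$ Gaussian matrix, and let $\E'$ denote the expectation conditional on the restriction of $G$ to $E$. Let $Z_L\subset\R^j$ be the compact convex set with support function
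\[
h_{Z_L}(\theta):=\E'h_{GL}(\theta)=\E'h_L(G^{\mathsf T}\theta),
\]
and define $Z_{L'}$ in the same way. Both sets contain $o$.

The component of $G^{\mathsf T}\theta$ in $E^\perp$ is $\|\theta\|$ times a standard Gaussian vector of $E^\perp$, independent of the restriction of $G$ to $E$. Its law is rotation invariant, so $\bar h_L\le\bar h_{L'}$ implies $Z_L\subset Z_{L'}$. Furthermore, $h_L$ and $h_{L'}$ are $\beta$-Lipschitz along $E^\perp$. By Gaussian concentration,
\[
\E'|h_{GL}(\theta)-h_{Z_L}(\theta)|^j\le(C\sqrt j\,\beta\|\theta\|)^j,
\]
and likewise for $L'$.

Fix $\eta_1\le2^{-j-1}$. If $\beta$ is small enough, Lemma~\ref{lem:random} applies conditionally to the pairs $(GL,Z_L)$, $(GL',Z_{L'})$ and $(GL'+B_j,Z_{L'}+B_j)$. The first two give
\[
\E'|GL|\le|Z_{L'}|+\eta_1|Z_{L'}+B_j|\le\E'|GL'|+2\eta_1|Z_{L'}+B_j| .
\]
As $|Z_{L'}+2B_j|\le2^j|Z_{L'}+B_j|$, the third gives $|Z_{L'}+B_j|\le2\E'|GL'+B_j|$. Therefore
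\[
\E|GL|\le\E|GL'|+4\eta_1\E|GL'+B_j| .
\]
The claim follows from Steiner's formula in $\R^j$ and \eqref{eq:tsirelson}, if $\eta_1$ is small in terms of $j$ and $\eta_2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}

Here $n$ is large in terms of $\alpha$, $j$ and $\eta$.

\paragraph{Step 1: Choice of the subspace.}
The algorithm of Theorem~\ref{thm:finite}~iii) gives admissible polytopes $P^*\subset K\subset Q^*$ with $V_j(Q^*)\le C_1V_j(P^*)$, where $C_1:=C\sqrt j\,\alpha^{-2j}$. Put $\eta_2:=\eta/(2e\sqrt j\,C_1)$ and $\tau:=\tau_j(Q^*)$, and take $\beta$ from Lemma~\ref{lem:compare}. By Lemma~\ref{lem:tube}, we have $Q^*\subset E+\beta\tau B_n$ for a subspace $E$ of dimension $m-1$, where $m$ does not depend on $n$ or $K$. The subspace is determined by $Q^*$, so the algorithm knows it.

We claim that for convex bodies $L,L'$ between $P^*$ and $Q^*$ and for $b\in(0,1]$,
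\begin{equation}\label{eq:transfer}
\bar h_L(u,bs)\le(1+\tfrac1n)\bar h_{L'}(u,s)\ \text{ for all }(u,s)\quad\Longrightarrow\quad b^jV_j(L)\le(1+\eta)V_j(L').
\end{equation}
Let $J$ be the linear map that is the identity on $E$ and multiplication by $b$ on $E^\perp$, and put $\tilde L:=(1+\frac1n)^{-1}JL$. Then $\tilde L\subset E+\beta\tau B_n$ and $\bar h_{\tilde L}\le\bar h_{L'}$. The map $bJ^{-1}$ has norm at most $1$. So \eqref{eq:contr}, Lemma~\ref{lem:compare} and Lemma~\ref{lem:W}~iii) give
\[
(1+\tfrac1n)^{-j}b^jV_j(L)\le V_j(\tilde L)\le V_j(L')+\eta_2e\sqrt j\,V_j(Q^*)\le(1+\tfrac\eta2)V_j(L').
\]
This proves \eqref{eq:transfer}.

\paragraph{Step 2: Choice of the directions.}
Let $\mathbb S$ be the unit sphere of $E^\perp$, and equip $E\times\R$ with the norm
\[
\|(u,s)\|_*:=h_\cE(u)+|s|\max_{v\in\mathbb S}h_\cE(v).
\]
Every admissible $L$ satisfies
\begin{equation}\label{eq:norms}
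\frac1{2n}\|(u,s)\|_*\le\bar h_L(u,s)\le n^3\|(u,s)\|_* .
\end{equation}
The upper bound is clear. For the lower bound, convexity and the symmetry of $\cE$ give $\bar h_\cE(u,s)\ge h_\cE(u)$ and
\[
\bar h_\cE(u,s)\ge|s|\int_{\mathbb S}h_\cE\,d\sigma\ge\frac{|s|}n\max_{\mathbb S}h_\cE .
\]
Let $\cU$ be an $n^{-6}$-net of the unit sphere of $\|\cdot\|_*$, with $\#\cU\le(3n^6)^m$.

Let $\omega$ be the measure of a cap $\{w\in\mathbb S:\ip{v}{w}\ge\alpha\}$, where $v\in\mathbb S$. The area of a cap is at least the area of its base, so $1/\omega\le2n(1-\alpha^2)^{-n/2}$. Define the symmetric kernel $r(v,w):=\omega^{-1}\mathbf 1\{\ip{v}{w}\ge\alpha\}$ on $\mathbb S$. By rotational symmetry there is $a\in[\alpha,1]$ such that
\[
\int r(v,w)\,d\sigma(w)=1,\qquad\int r(v,w)\,w\,d\sigma(w)=av\qquad(v\in\mathbb S).
\]
Put $\ell:=\lceil n^{14}\,\#\cU/\omega\rceil$. For $w_1,\dots,w_\ell\in\mathbb S$ write
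\[
\lambda(v):=\frac1\ell\sum_{i}r(v,w_i)-1,\qquad y(v):=\frac1\ell\sum_{i}r(v,w_i)w_i-av,\qquad
\hat h_L(u,s):=\frac1\ell\sum_{i}h_L(u+sw_i).
\]
If the $w_i$ are independent and uniformly distributed, then $\E(\lambda(v)^2+\|y(v)\|^2)\le2/(\ell\omega)\le2n^{-14}$. By Markov's inequality,
\begin{equation}\label{eq:design}
\int\big(|\lambda|+\|y\|\big)\,d\sigma\le8n^{-7}
\end{equation}
with probability at least $3/4$. By Chebyshev's inequality and a union bound,
\begin{equation}\label{eq:cheb}
|\hat h_K-\bar h_K|\le n^{-3}\quad\text{on }\cU
\end{equation}
with probability at least $1-n^{-2}$. For parts i) and ii) we fix points $w_i$ that satisfy both \eqref{eq:design} and \eqref{eq:cheb}. For part iii) we require only \eqref{eq:design}, which does not involve the unknown body.

\paragraph{Step 3: The polytopes.}
Let $L$ be admissible and $(u,s)\in\cU$. We have the identities
\[
u+sav=\frac1\ell\sum_ir(v,w_i)(u+sw_i)-\big(\lambda(v)u+sy(v)\big),\qquad
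u+sw_i=\int r(v,w_i)\Big(u+\frac sav\Big)d\sigma(v).
\]
Apply the sublinear function $h_L$ to both. Then integrate the first over $v$ and average the second over $i$. By \eqref{eq:design}, each error term is at most $8n^{-4}/a\le n^{-3}$. Hence
\begin{equation}\label{eq:sandwich}
\bar h_L(u,as)-n^{-3}\le\hat h_L(u,s)\le\bar h_L(u,s/a)+n^{-3}.
\end{equation}

For each of the directions $u+sw_i$, with $(u,s)\in\cU$ and $i\le\ell$, take a point of $K$ that is extreme in this direction, together with the supporting halfspace. This needs $\ell\cdot\#\cU\le(1-\alpha^2)^{-n/2+o(n)}$ calls. Let $P$ be the convex hull of $P^*$ and these points, and let $Q$ be the intersection of $Q^*$ with these halfspaces. Then $\hat h_P=\hat h_K=\hat h_Q$ on $\cU$. So \eqref{eq:sandwich} gives, on $\cU$,
\[
\bar h_Q(u,as)\le\bar h_P(u,s/a)+2n^{-3}.
\]
If \eqref{eq:cheb} holds, it also gives
\[
\bar h_Q(u,as)\le\bar h_K(u,s)+2n^{-3},\qquad\bar h_K(u,s)\le\bar h_P(u,s/a)+2n^{-3}.
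\]
By \eqref{eq:norms}, all these functions are $(n^3/\alpha)$-Lipschitz for $\|\cdot\|_*$, and those on the right are at least $1/(2n)$ on the unit sphere. Thus each of the three inequalities holds on all of $E\times\R$ if the additive error is replaced by a factor $1+\frac1n$.

Now substitute $as$ for $s$ in the first and third inequalities. Apply \eqref{eq:transfer} to $(L,L',b)=(Q,P,a^2)$, $(Q,K,a)$ and $(K,P,a)$. Since $a\ge\alpha$, this proves parts iii), ii) and i), respectively.\qed

\section{Lower bounds and proofs of the main theorems}\label{sec:final}

\subsection{The Euclidean ball}

The argument below is that of B\'ar\'any and F\"uredi \cite{BF87,BF88}, combined with \eqref{eq:iso} as in \cite{BHK}.

\begin{lemma}\label{lem:ball}
Let $a\in[1/n,1)$ and $N\le n^{-1}(1-a^2)^{-(n-1)/2}$, and let $j\in[n]$.
\begin{enumerate}
\item[i)] Every polytope $P\subset B_n$ with at most $N$ vertices satisfies $V_j(P)\le(a+\frac1n)^jV_j(B_n)$.
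\item[ii)] Every polytope $Q\supset B_n$ with at most $N$ facets satisfies $V_j(Q)\ge(1-\frac1n)^ja^{-j}V_j(B_n)$.
\item[iii)] No deterministic algorithm with at most $N$ calls estimates $V_j$ within a factor smaller than $(1-\frac1n)^ja^{-j}(a+\frac1n)^{-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take at most $N$ points $x_i\in B_n$, and let $D$ be the convex hull of these points and $\frac1nB_n$. The cap $\{v:\ip{v}{x_i}>a\}$ of the unit sphere lies in a ball of radius $\sqrt{1-a^2}$. By the monotonicity of surface area, its measure is at most $(1-a^2)^{(n-1)/2}$. So $h_D\le a$ on a set of measure at least $1-\frac1n$. It follows that $\int h_D\,d\sigma\le a+\frac1n$, and that the polar body satisfies $|D^\circ|\ge(1-\frac1n)a^{-n}|B_n|$. By \eqref{eq:iso},
\[
V_j(D)\le(a+\tfrac1n)^jV_j(B_n),\qquad V_j(D^\circ)\ge(1-\tfrac1n)^ja^{-j}V_j(B_n).
\]
A polytope as in i) is contained in such a set $D$, and a polytope as in ii) contains such a set $D^\circ$. This proves i) and ii).

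For iii), run the algorithm on $K=B_n$ with $\cE_0=\frac1nB_n$. If it submits a point $x\in B_n$, record $x$. If it submits a point $x\notin B_n$, or a direction $x$, answer with $x/\|x\|$ and record this unit vector. Form $D$ from the recorded points. Then $\cE_0\subset D\subset D^\circ\subset n^2\cE_0$, and all answers are valid for both $D$ and $D^\circ$. The output $v$ must therefore satisfy $v\le V_j(D)$ and $V_j(D^\circ)\le\lambda v$, where $\lambda$ is the factor guaranteed by the algorithm.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:oracle}}

Fix $\alpha'\in(\alpha,1)$, and choose $j_0$ such that $C\sqrt j\le(\alpha'/\alpha)^j$ for all $j\ge j_0$. Apply Theorem~\ref{thm:finite} with $\alpha'$. For each $j<j_0$, apply also Proposition~\ref{prop:small} with $\alpha'$ and $1+\eta=\alpha'/\alpha$. Take the convex hull $P$ of the inner polytopes and the intersection $Q$ of the outer ones.

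Using parts i) and ii), we obtain polytopes that satisfy the inequalities of Theorem~\ref{thm:main}~i) and have at most $(1-\alpha'^2)^{-n/2+o(n)}$ vertices and facets. As $\alpha'$ may be arbitrarily close to $\alpha$, this proves Theorem~\ref{thm:main}~i). By Lemma~\ref{lem:ball}, for each fixed $a\in(0,\alpha)$ and all large $n$, both $N_j^i(B_n,\alpha)$ and $N_j^o(B_n,\alpha)$ exceed $n^{-1}(1-a^2)^{-(n-1)/2}$ for every $j$. Letting $a$ tend to $\alpha$ gives Theorem~\ref{thm:main}~ii).

For Theorem~\ref{thm:oracle}, take $\alpha:=(1+\eps)^{-1/2}$, so that $(1-\alpha^2)^{-1}=1+1/\eps$. Using part iii) in the construction above, we find $P\subset K\subset Q$ with $V_j(Q)\le(1+\eps)^jV_j(P)$ for all $j$. The algorithm returns the numbers $V_j(P)$. The matching lower bound is Lemma~\ref{lem:ball}~iii), again with $a$ tending to $\alpha$ from below.\qed

\subsection{Proof of Corollary~\ref{cor:moderate}}

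The function $\phi(t):=-\frac n2\ln(1-t)$ is convex, with $\phi(0)=0$ and $\phi(\rho^2)=\ln N$. Also $n\rho^2\le2\ln N$ and $n\rho^2\to\infty$. Fix $\eta\in(0,1)$. For $\alpha:=(1-\eta)\rho$ and large $n$ we have
\[
\ln(n^CM)\le(1-\eta)^2\ln N+12\sqrt{2\ln N\ln n}+C\ln n\le\ln N .
\]
So Theorem~\ref{thm:finite} applies, and $(C\sqrt j)^{1/j}\to1$.

In the other direction, let $a:=(1+\eta)\rho$. If $a\ge1$, the required bounds follow from the monotonicity of $V_j$. Otherwise $\phi(a^2)\ge(1+\eta)^2\ln N$, so Lemma~\ref{lem:ball} applies for large $n$, and $1/n=o(a)$. Letting $\eta\to0$ completes the proof.\qed

\appendix
\section{Auxiliary estimates}

\paragraph{Proof of Lemma~\ref{lem:W}.}
Part i) follows from homogeneity. For ii), note that for $d\ge0$,
\[
\max\{d-\tfrac1n,0\}^2\ge d^2-\tfrac{2d}n\ge(1-\tfrac1n)d^2-\tfrac1n .
\]
By \eqref{eq:hadwiger}, this gives $W(L+\frac1nB_n)\le e^{\pi/n}(1-\frac1n)^{-n/2}W(L)$, and the factor tends to $\sqrt e<2$.

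For iii), put $a_k:=k!\,V_k(L)$. By log-concavity, $a_k\le a_j(a_j/a_{j-1})^{k-j}=a_j(j\tau)^{k-j}$ for all $k$. Hence
\[
\sum_k\tau^{j-k}V_k(L)\le\frac{j!}{j^j}V_j(L)\sum_{k\ge0}\frac{j^k}{k!}=\frac{j!\,e^j}{j^j}V_j(L)\le e\sqrt j\,V_j(L).
\]
This proves the lemma.\qed

\paragraph{Proof of Lemma~\ref{lem:regular}.}
Let $g$ and $\xi$ be independent standard Gaussian vectors, and let $g':=\alpha g+\sqrt{1-\alpha^2}\,\xi$. Given $g$, the vector $g'$ has law $\nu_g$, and
\[
\ln\frac{d\nu_g}{d\gamma}(g')=-\frac n2\ln(1-\alpha^2)+\zeta,\qquad\zeta:=\frac12\ip{g'-\xi}{g'+\xi}.
\]
The Gaussian vectors $g'\mp\xi$ are independent, and their coordinates have variances $2(1\mp\sqrt{1-\alpha^2})$. So $\zeta$ is distributed as $\alpha$ times the inner product of two independent standard Gaussian vectors. For $0\le t\le\frac12$ it follows that
\[
\E e^{t\zeta/\alpha}=(1-t^2)^{-n/2}\le e^{nt^2}.
\]
With $t=6\sqrt{(\ln n)/n}$, Markov's inequality gives $\mathbb P(\zeta>12\alpha\sqrt{n\ln n})\le n^{-36}$. In other words, the mean of $\nu_g(\{d\nu_g/d\gamma>M\})$ over $g$ is at most $n^{-36}$. A second application of Markov's inequality finishes the proof.\qed

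\paragraph{Proof of Lemma~\ref{lem:random}.}
By John's theorem there is a linear map $\Lambda$ with $B_j\subset\Lambda(Z-Z+B_j)\subset\sqrt jB_j$. Then $\Lambda$ has norm at most $\sqrt j$, and $\Lambda Z\subset\sqrt jB_j$. The Rogers--Shephard inequality gives $|\Lambda(Z+B_j)|\ge\binom{2j}{j}^{-1}|B_j|$. The pair $(\Lambda A,\Lambda Z)$ satisfies the hypothesis with $\sqrt j\beta_1$ in place of $\beta_1$. It therefore suffices to show that $\E|A|-|Z|\to0$ as $\beta_1\to0$, uniformly over all pairs with $Z\subset\sqrt jB_j$.

Let $R:=\max_{x\in A}\|x\|$. Then $R\le\sum_{i\le j}(|h_A(e_i)|+|h_A(-e_i)|)$, so $\E R^j$ is bounded in terms of $j$ for $\beta_1\le1$. For a finite $\eps$-net $\mathcal N$ of the unit sphere, the Hausdorff distance $d_H$ of $A$ and $Z$ satisfies
\[
d_H\le\max_{\theta\in\mathcal N}|h_A(\theta)-h_Z(\theta)|+\eps(R+\sqrt j).
\]
Choosing first $\eps$ and then $\beta_1$, we see that $\E d_H^{\,j}\to0$ uniformly. Finally, Steiner's formula gives $\big||A|-|Z|\big|\le C_j(R+\sqrt j)^{j-1}d_H$, with $C_j$ depending only on $j$. H\"older's inequality completes the proof.\qed

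\end{document}
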